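\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\cal F}}
\def\B{{\cal B}}
\def\K{{\cal K}}
\def\N{{\cal N}}
\def\G{{\cal G}}
\def\Bbar{{\overline{B}}}
\def\pa{{\partial}}
\def\la{\langle}
\def\ra{\rangle}
\def\ep{\epsilon}
\def\Im{\operatorname{Im}}

\title{Fixed angle inverse scattering with one-sided illumination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study the recovery of a compactly supported real potential in $\R^3$ from its response to plane waves which all come from one side. For every smooth potential, we prove that the potentials with the same response to one plane wave form a compact, finite dimensional, real analytic set. No a priori bound is imposed on them. We then prove that, at every potential and for every first direction, almost every second direction gives local uniqueness and Lipschitz stability. The two directions may be arbitrarily close. Global uniqueness holds for any $N$ pairwise non-parallel directions, where $N$ depends only on the size of the true potential, and $N=1$ if that potential is small. The earlier results for arbitrary potentials needed a wave from the opposite direction or a complementary solution.

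The proofs use a sequence of conservation laws on the wave front, and a weighted estimate at complex frequencies which we combine with analytic continuation in the incident direction. Whether one wave always gives uniqueness remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

We wish to recover a potential from a few scattering experiments when sources can be placed on only one side of it. We work in three space dimensions, and we seek results which hold for every potential, however large.

Let $B$ be the open unit ball of $\R^3$, let $q$ be a real function vanishing outside $B$, and let $\omega\in S^2$. With $\Box=\pa_t^2-\Delta$, let $U=U_{q,\omega}$ solve
\begin{subequations}
\begin{align}
(\Box+q)U=0,&\qquad\text{on }\R^3\times\R,\label{eq:Ude}\\
U=\delta(t-x\cdot\omega),&\qquad\text{for }t<-1.\label{eq:Uic}
\end{align}
\end{subequations}
The measurement, for $T\le\infty$, is the trace of the scattered wave
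\[
\F_{\omega,T}(q):=\big(U_{q,\omega}-\delta(t-x\cdot\omega)\big)\big|_{\pa B\times(-\infty,T)}.
\]
We consider two questions.
\begin{itemize}
\item (The single wave problem) Does $\F_{\omega,T}(q)$, for one $\omega$ and large $T$, determine $q$?
\item (The one-sided problem) Do finitely many waves with directions in a narrow cone determine $q$, and how many are needed?
\end{itemize}

The first question is the classical fixed angle problem. It is the case $A=I$, $b=0$, $c=-q$ of the $c$ determination problem of Oksanen, Rakesh and Salo \cite{ors}, who record it as open.\footnote{An earlier claim of a solution is discussed in \cite{rs20a}. The preprint \cite{si} also addresses the problem. We use neither.} One wave distinguishes the zero potential from all others \cite{blm}. It distinguishes two potentials if both are small \cite{stefanov,bclmrv}, or if their difference is almost symmetric or horizontally controlled \cite{rs20b}. Stefanov \cite{stefanov} proved local uniqueness near generic potentials. These results say little about the potentials which share their data with a given large potential.

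The known uniqueness theorems for arbitrary potentials use a second solution, which lives on the other side of the wave front $t=x\cdot\omega$. Rakesh and Salo \cite{rs20a,rs20b} obtain it from the plane wave with direction $-\omega$, and Ma and Salo \cite{ms22} extend this to certain Riemannian metrics. In \cite{ors} it is a complementary solution, generated by an additional source on $\pa B$. In each case the two solutions are joined along the front so that the Bukhgeim--Klibanov method applies. The joining is not available for two plane waves in general position.

{\em For the single wave problem, we show that the ambiguity is at most compact and finite dimensional, for every smooth potential.} The competing potentials are arbitrary real $H^2$ functions supported in $\Bbar$. We also show that a finite observation time gives all the information contained in the infinite one. See Theorem \ref{thm:one}.

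{\em For the one-sided problem, we show that two waves give local uniqueness and Lipschitz stability at every potential.} The first direction is arbitrary and the second has only to avoid a closed null set, so the angle between them can be as small as we like. See Theorem \ref{thm:two}. Theorem \ref{thm:global} gives global uniqueness from finitely many arbitrary directions.

The main technical points are the following.
\begin{itemize}
\item The Dirichlet energy of every coefficient of the progressing wave expansion is determined by the data. This bounds all the Sobolev norms of a competing potential. The energies play the role which heat invariants play in the compactness of isospectral sets \cite{bruning}.
\item We estimate the Fourier transform of an invisible perturbation at complex frequencies. One wave controls roughly half of these frequencies, uniformly in the imaginary part. The tool is an inequality of H\"ormander \cite{hormander}. Complex wave numbers are used in a different way in \cite{hzzz}, to find the convex support of a potential which has one sign near its boundary.
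\item The perturbations invisible to the first wave form a finite dimensional space. Within this space, invisibility can be continued analytically in the second direction to the whole sphere, and then every frequency is controlled by some direction. This takes the place of the complementary solution.
\end{itemize}
We also use the fact that the nonlinear part of the data is smoother than the potential, and the resulting Fredholm property. This is well known: see \cite{stefanov,ruiz}, and \cite{er,mu} for backscattering. We prove the finite time version that we need.

We do not settle the single wave problem, since we do not prove that the set in Theorem \ref{thm:one} is always a point. Theorem \ref{thm:two} is a local statement, and the velocity is constant throughout.

\section{Statements of the main results}\label{sec:main}

For $s\ge2$, let $X^s$ be the space of real functions in $H^s(\R^3)$ which vanish outside $B$, and let $X^s_\C$ be its complexification. We put $X=X^2$ and $X^\infty=\bigcap_sX^s$. Recall that $H^s(\R^3)$ is an algebra of continuous functions for $s\ge2$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, $\la\xi\ra=(1+|\xi|^2)^{1/2}$, and $a\lesssim b$ for $a\le Cb$. The dot product on $\C^3$ is bilinear, $\zeta^2=\zeta\cdot\zeta$, and
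\[
\hat h(\zeta)=\int e^{-ix\cdot\zeta}h(x)\,dx,\qquad\text{so that}\qquad\hat h(\xi+i\eta)=\widehat{e^{x\cdot\eta}h}\,(\xi).
\]
We call a map of complex Banach spaces {\em entire} if it is holomorphic and bounded on bounded sets. By Cauchy's estimate it is then Lipschitz on bounded sets. We fix $\chi_1\in C_c^\infty(2B)$ equal to $1$ near $\Bbar$.

For $k\in\C$, the operator $P_{k,\omega}:=-\Delta-2ik\,\omega\cdot\nabla$ has the right inverse
\[
G_{k,\omega}h(x):=\int\frac{e^{ik(|x-x'|-\omega\cdot(x-x'))}}{4\pi|x-x'|}\,h(x')\,dx'
\]
on compactly supported functions. The following standard facts are proved in the appendix.

\begin{prop}[The forward problem]\label{prop:forward}
Given $s\ge2$ and $M>0$, there are $\gamma\ge1$ and $C$ so that the following hold whenever $q\in X^s_\C$, $\|q\|_{H^s}\le M$, $\omega\in S^2$ and $\Im k\ge\gamma$.
\begin{enumerate}[(a)]
\item The equation $m=1-G_{k,\omega}(qm)$ has a unique solution $m=m_q(x,k,\omega)$ in $H^s_{loc}$, and
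\begin{equation}\label{eq:mest}
\|m-1\|_{H^s(2B)}\le C/|k|.
\end{equation}
As a function with values in $H^s(2B)$, $m$ is holomorphic in a complex neighborhood of $(q,k,\omega)$.
\item We have $U_{q,\omega}=\delta(t-x\cdot\omega)+u(x,t-x\cdot\omega)$, where $u(x,t)=0$ for $t<0$ and
\[
\int_0^\infty e^{ikt}u(x,t)\,dt=m(x,k,\omega)-1.
\]
For $T<\infty$, the map $\F_{\omega,T}:X_\C\to L^2(\pa B\times(-\infty,T))$ is entire.
\item The scattered wave on $\{|x|>1,\ t<T\}$ is a linear function of $\F_{\omega,T}(q)$.
\end{enumerate}
\end{prop}

Up to a constant factor, the far field pattern of $U$ is
\[
\alpha_q(t,\theta):=\int q(x)\,U_{q,\omega}(x,t+x\cdot\theta)\,dx,\qquad\theta\in S^2.
\]
The map $(k,\theta)\to\xi=k(\theta-\omega)$ is a diffeomorphism of $(\R\setminus0)\times(S^2\setminus\{\omega\})$ onto $\{\xi\cdot\omega\ne0\}$, with $d\xi=k^2(1-\theta\cdot\omega)\,dk\,d\theta$. Fix a real $\chi\in C_c^\infty((-3,3))$ equal to $1$ near $[-2,2]$. We define the {\em Born approximation} $\B_\omega(q)$ of the truncated data by
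\begin{equation}\label{eq:Bdef}
\widehat{\B_\omega(q)}\big(k(\theta-\omega)\big):=\int e^{ikt}\chi(t)\,\alpha_q(t,\theta)\,dt.
\end{equation}

\begin{prop}[The Born approximation]\label{prop:born}~
\begin{enumerate}[(a)]
\item $\B_\omega(q)$ is a linear function of $\F_{\omega,4}(q)$.
\item $\B_\omega(q)=q+\K_\omega(q)$, where $\K_\omega:X^s_\C\to H^{s+1/4}(\R^3)$ is entire for every $s\ge2$, with bounds independent of $\omega$. Further, $\K_\omega'(0)=0$.
\item For every $q\in X$, the derivative $\B_\omega'(q):X\to H^2(\R^3)$ has a finite dimensional kernel and a closed range.
\end{enumerate}
\end{prop}

Our first theorem describes the set
\[
Z_T(q):=\{q'\in X:\ \F_{\omega,T}(q')=\F_{\omega,T}(q)\}.
\]

\begin{theorem}[One wave]\label{thm:one}
Suppose $q\in X^\infty$, $\omega\in S^2$ and $4\le T\le\infty$.
\begin{enumerate}[(a)]
\item $Z_T(q)$ is a compact subset of $X^\infty$. For each $s$ there is an $\ell$ so that $\sup_{q'\in Z_T(q)}\|q'\|_{H^s}$ is bounded in terms of $\|q\|_{C^\ell}$ alone.
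\item Near each of its points, $Z_T(q)$ is the zero set of a real analytic function on a finite dimensional real analytic submanifold of $X$.
\item There is a finite $T_*$ so that $Z_{T_*}(q)=Z_\infty(q)$.
\end{enumerate}
\end{theorem}

By (c), the single wave problem with a large finite time, allowed to depend on $q$, is equivalent to the problem with $T=\infty$. For the equivalence of the latter with the formulation by scattering amplitudes, see \cite{rs20b}.

\begin{theorem}[Two waves]\label{thm:two}
For every $q\in X$ and $\omega_1\in S^2$ there is a closed set $E\subset S^2$, contained in the zero set of a nonzero real analytic function, with the following property. If $\omega_2\notin E$, there are $T<\infty$, $C>0$ and a neighborhood of $q$ in $X$ on which
\[
\|q_1-q_2\|_{H^2}\le C\Big(\|\B_{\omega_1}(q_1)-\B_{\omega_1}(q_2)\|_{H^2}+\|\F_{\omega_2,T}(q_1)-\F_{\omega_2,T}(q_2)\|_{L^2}\Big).
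\]
In particular, the map $(\F_{\omega_1,4},\F_{\omega_2,T})$ is injective on this neighborhood.
\end{theorem}

\begin{theorem}[Global uniqueness]\label{thm:global}
There is an integer $\ell$ so that, for every $M>0$, there is an $N$ with the following property. Suppose $q\in X^\infty$, $\|q\|_{C^\ell}\le M$, and $\omega_1,\dots,\omega_N$ are pairwise non-parallel unit vectors. If $q'\in X$ and
\[
\F_{\omega_j,4}(q')=\F_{\omega_j,4}(q),\qquad j=1,\dots,N,
\]
then $q'=q$. If $M$ is small enough, one may take $N=1$.
\end{theorem}

\noindent Remarks:
\begin{itemize}
\item In Theorem \ref{thm:two} no potential is excluded. The set $E$ has measure zero and is nowhere dense. Our proof gives no bound for $T$.
\item In Theorem \ref{thm:global} the directions may lie in an arbitrarily narrow cone, and $q'$ is not assumed to be small or to satisfy any bound. The single wave results for small potentials in \cite{stefanov,bclmrv} need both potentials to be small.
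\end{itemize}

Theorem \ref{thm:two} rests on two propositions about the space of perturbations which are invisible to first order,
\[
\N_\omega(q):=\{f\in X:\ \F_{\omega,T}'(q)f=0\text{ for all }T<\infty\}.
\]
The symbol of $P_{k,\omega}$ is $\zeta^2+2k\,\omega\cdot\zeta$. If $\omega\cdot\zeta\ne0$, it vanishes exactly when $k$ equals
\[
\kappa(\zeta,\omega):=-\frac{\zeta^2}{2\,\omega\cdot\zeta}.
\]
A condition on $\kappa$ will always include the requirement $\omega\cdot\zeta\neq0$.

\begin{prop}[The frequencies controlled by one wave]\label{prop:half}
For $q\in X$ there are $L_0$ and $C$ so that, for all $\omega\in S^2$, $f\in\N_\omega(q)$, $\eta\in\R^3$ and $L\ge L_0$,
\[
\int_{\{\xi\,:\ \Im\kappa(\xi+i\eta,\omega)\ge L\}}|\hat f(\xi+i\eta)|^2\,d\xi\le\frac{C}{L^2}\,\|e^{x\cdot\eta}f\|^2.
\]
\end{prop}

For $|\xi|\gg|\eta|$, the sign of $\Im\kappa$ is that of $\theta\cdot\eta$, where $\theta$ is the reflection of $\omega$ in the plane $\xi^\perp$. So one wave controls the frequencies which reflect it towards increasing weight.

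\begin{prop}[Finite dimensional spaces are visible]\label{prop:visible}
Suppose $q\in X$ and $V$ is a finite dimensional subspace of $X$. Then
\[
E:=\{\omega\in S^2:\ V\cap\N_\omega(q)\ne\{0\}\}
\]
is closed and is contained in the zero set of a nonzero real analytic function.
\end{prop}

The article is organized as follows.
\begin{itemize}
\item Section \ref{sec:born} proves Proposition \ref{prop:born}.
\item Section \ref{sec:one} proves Theorem \ref{thm:one}.
\item Section \ref{sec:two} proves Propositions \ref{prop:half} and \ref{prop:visible}, and then Theorem \ref{thm:two}.
\item Section \ref{sec:global} proves Theorem \ref{thm:global}.
\item The appendix treats the forward problem, H\"ormander's inequality and three elementary lemmas.
\end{itemize}

\section{The Born approximation}\label{sec:born}

We prove Proposition \ref{prop:born}, and drop $\omega$ from the notation.

(a) Let $h\in C_c^\infty((-3,3))$. Choose $\chi_0\in C_c^\infty(\R^3)$ equal to $1$ near $\Bbar$, with support so close to $\Bbar$ that $\chi_0(x)h(t-x\cdot\theta)$ is supported in $t<4$. The scattered wave $U^{sc}=U-\delta(t-x\cdot\omega)$ satisfies $\Box U^{sc}=-qU$, and $\Box h(t-x\cdot\theta)=0$. Hence
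\[
\int\alpha_q\,h\,dt=\la qU,\chi_0\,h(t-x\cdot\theta)\ra=-\la U^{sc},[\Box,\chi_0]\,h(t-x\cdot\theta)\ra.
\]
The right side involves $U^{sc}$ only on $\{|x|>1,\ t<4\}$. Take $h=e^{ikt}\chi$ and use Proposition \ref{prop:forward}(c).

(b) Let $\|q\|_{H^s}\le M$, let $\gamma$ be as in Proposition \ref{prop:forward}, and write $\lambda=l+i\gamma$ with $l\in\R$. The term $\delta(t-x\cdot\omega)$ of $U$ contributes to $\alpha_q$ a distribution supported in $|t|\le2$, so it contributes $\hat q(k(\theta-\omega))$ to \eqref{eq:Bdef}. The remaining part $\alpha^1$ of $\alpha_q$ satisfies
\[
\int e^{i\lambda t}\alpha^1(t,\theta)\,dt=\hat p_\lambda\big(\lambda(\theta-\omega)\big),\qquad p_\lambda:=q\,(m_q(\cdot,\lambda,\omega)-1),
\]
and $\|p_\lambda\|_{H^s}\lesssim\la l\ra^{-1}$ by \eqref{eq:mest}. Inverting this transform,
\[
\widehat{\K(q)}\big(k(\theta-\omega)\big)=\frac1{2\pi}\int_\R\hat\chi(\lambda-k)\,\hat p_\lambda\big(\lambda(\theta-\omega)\big)\,dl,
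\]
where $\hat\chi(\lambda-k)$ decays rapidly in $l-k$. Put $\nu(k,\theta)=\la k(\theta-\omega)\ra^s\la k\ra^{5/4}$. Then
\[
\la\xi\ra^{2s+1/2}\,d\xi\lesssim\nu(k,\theta)^2\,dk\,d\theta,\qquad\nu(k,\theta)\lesssim\la k-l\ra^{s+5/4}\,\nu(l,\theta).
\]
Young's inequality for each $\theta$, followed by Lemma \ref{lemma:trace}, gives
\[
\|\K(q)\|^2_{H^{s+1/4}}\lesssim\int_\R\int_{S^2}\nu(l,\theta)^2\big|\hat p_\lambda(\lambda(\theta-\omega))\big|^2d\theta\,dl
\lesssim\int_\R\la l\ra^{1/2}\|p_\lambda\|_{H^s}^2\,dl\lesssim1.
\]
By Subsection \ref{subsec:forward}, $p_\lambda=\sum_{j\ge1}(-qG_{\lambda,\omega})^jq$, and the $j$th term has $H^s$ norm $\lesssim2^{-j}\la l\ra^{-1}$. Applying the estimate to each term, we see that $\K$ is a uniformly convergent sum of continuous homogeneous polynomials of degree at least two on $\{\|q\|_{H^s}\le M\}$. Since $M$ is arbitrary, (b) follows.

(c) For $f\in X$ we have $f=\B'(q)f-\K'(q)f$, and $f$ vanishes outside $B$. Therefore
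\begin{equation}\label{eq:fredholm}
\|f\|_{H^2}\lesssim\|\B'(q)f\|_{H^2}+\|\K'(q)f\|_{H^2(B)}.
\end{equation}
The map $f\to\K'(q)f|_B$ is compact into $H^2(B)$ by (b), and (c) follows.

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

We rotate so that $\omega=(0,0,1)$, and write $x=(y,z)$. We abbreviate $Z_T(q)$ to $Z_T$. Each $Z_T$ is closed in $X$ and contained in $Z_4$. Let $q'\in Z_4$; objects associated with $q'$ carry a prime.

\medskip\noindent\underline{Smoothness}

By Proposition \ref{prop:born},
\begin{equation}\label{eq:fixed}
q'-q=\K(q)-\K(q').
\end{equation}
So $q'\in X^s$ implies $q'\in X^{s+1/4}$, and hence $q'\in X^\infty$.

\medskip\noindent\underline{Conservation laws on the front}

For a smooth compactly supported potential, the function $u(x,t)$ of Proposition \ref{prop:forward} is smooth on $t\ge0$, and $u(y,z,0)=-\frac12\int_{-\infty}^zq(y,z')\,dz'$; see \cite[Proposition 1.1]{rs20a}. Equation \eqref{eq:Ude} reads $2\pa_z\pa_tu=(\Delta-q)u$ for $t>0$. Thus the coefficients $b_0:=1$ and $b_j(x):=\pa_t^{j-1}u(x,0+)$, $j\ge1$, of the progressing wave expansion are real and satisfy
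\begin{equation}\label{eq:transport}
2\pa_zb_{j+1}=(\Delta-q)b_j,\qquad j\ge0.
\end{equation}
By Proposition \ref{prop:forward}(c), $U=U'$ on $\{|x|>1,\ t<4\}$. Hence
\begin{equation}\label{eq:shell}
b_j=b_j'\qquad\text{for }1<|x|<3,\quad j\ge0.
\end{equation}

Let $\Omega=2B$ and define
\[
e(i,j):=\int_\Omega\nabla b_i\cdot\nabla b_j+q\,b_ib_j.
\]
We write $\equiv$ for equality up to an integral over $\pa\Omega$ of a fixed expression in the $b_j$ and their first derivatives. By \eqref{eq:shell}, such integrals are the same for $q$ and $q'$. Green's formula and \eqref{eq:transport} give
\[
e(i,j)\equiv-2\int_\Omega(\pa_zb_{i+1})\,b_j.
\]
For $j=0$ the right side is $\equiv0$. For $j\ge1$ we integrate by parts again:
\[
e(i,j)\equiv2\int_\Omega b_{i+1}\,\pa_zb_j=\int_\Omega b_{i+1}(\Delta-q)b_{j-1}\equiv-e(i+1,j-1).
\]
So $e(j,j)\equiv(-1)^je(2j,0)\equiv0$, that is,
\begin{equation}\label{eq:conserved}
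\int_\Omega|\nabla b_j'|^2+q'\,(b_j')^2=\int_\Omega|\nabla b_j|^2+q\,b_j^2,\qquad j\ge1.
\end{equation}
Since $q=-2\pa_zb_1$, we have $qb_1^2=-\frac23\pa_z(b_1^3)$, so $\int_\Omega qb_1^2\equiv0$. Hence $\nabla b_1'$ and $\nabla b_1$ have the same norm in $L^2(\Omega)$, and
\begin{equation}\label{eq:L2}
\|q'\|=2\|\pa_zb_1'\|_{L^2(\Omega)}\le2\|\nabla b_1\|_{L^2(\Omega)}\lesssim\|q\|_{C^1}.
\end{equation}

\medskip\noindent\underline{A priori bounds}

In this step each constant is independent of $q'$ and is controlled by finitely many derivatives of $q$. Let $d_j=b_j'-b_j$ on $\Omega$, extended by zero. It is smooth and supported in $\Bbar$, we have $d_0=0$, and
\begin{equation}\label{eq:dj}
2\pa_zd_{j+1}=\Delta d_j-(q'b_j'-qb_j).
\end{equation}
By \eqref{eq:conserved}, \eqref{eq:L2} and the Gagliardo--Nirenberg inequality in $\R^3$,
\[
\|\nabla d_j\|^2\lesssim1+\|q'\|\,\|d_j\|_{L^4}^2\lesssim1+\|d_j\|^{1/2}\|\nabla d_j\|^{3/2},
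\]
and therefore
\begin{equation}\label{eq:H1}
\|d_j\|_{H^1}\lesssim1+\|d_j\|.
\end{equation}
Suppose $d_j$ is bounded in $H^1$. Then $q'b_j'$ is bounded in $L^{3/2}(B)\subset H^{-1}$, so $\pa_zd_{j+1}$ is bounded in $H^{-1}$ by \eqref{eq:dj}. With $D=\chi_1\int_{-\infty}^zd_{j+1}\,dz'$ we get
\[
\|d_{j+1}\|^2=-\int(\pa_zd_{j+1})\,D\lesssim\|D\|_{H^1}\lesssim\|d_{j+1}\|_{H^1}\lesssim1+\|d_{j+1}\|,
\]
using \eqref{eq:H1}. So $d_{j+1}$ is bounded in $L^2$, and then in $H^1$. By induction every $d_j$ is bounded in $H^1$.

We now read \eqref{eq:dj} as an elliptic equation for $d_j$. By \eqref{eq:L2} and Agmon's inequality,
\[
\|d_j\|_{H^2}\lesssim1+\|q'\|\,\|d_j\|_{L^\infty}\lesssim1+\|d_j\|_{H^1}^{1/2}\|d_j\|_{H^2}^{1/2},
\]
so every $d_j$ is bounded in $H^2$. Suppose every $d_j$ is bounded in $H^s$ for some integer $s\ge2$. Then $q'=q-2\pa_zd_1$ is bounded in $H^{s-1}$. Multiplication maps $H^{s-1}\times H^s$ into $H^{s-1}$, so \eqref{eq:dj} bounds $d_j$ in $H^{s+1}$.

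Thus $Z_4$ is bounded in every $H^s$. The bound for a given $s$ involves only finitely many $b_j$, hence finitely many derivatives of $q$. Since $Z_T$ is closed, (a) follows from Rellich's theorem.

\medskip\noindent\underline{The analytic structure}

Let $q_0\in Z_4$ and $V=\ker\B'(q_0)$. Regard $H^2(\R^3)$ as a real Hilbert space, and let $\Pi$ be the orthogonal projection onto the closed range of $\B'(q_0)$. The derivative of $\Pi\B$ at $q_0$ is onto this range and has kernel $V$. By the analytic implicit function theorem, the solutions near $q_0$ of
\[
\Pi\big(\B(q')-\B(q)\big)=0
\]
form a submanifold $\varphi(O)$. Here $O$ is a neighborhood of $0$ in $V$, and $\varphi$ is a real analytic embedding with $\varphi(0)=q_0$. By Proposition \ref{prop:born}(a), this submanifold contains $Z_4$ near $q_0$. So for $4\le T<\infty$ the set $Z_T$ is, near $q_0$, the image under $\varphi$ of the zero set of
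\[
g_T(v):=\int_{\pa B\times(-\infty,T)}\big(\F_{\omega,T}(\varphi(v))-\F_{\omega,T}(q)\big)^2.
\]
This proves (b) for finite $T$.

After shrinking $O$, the map $\varphi$ extends holomorphically to a complex neighborhood $O_\C$ of $O$. Each $\F_{\omega,T}$ is entire, so all the $g_T$ are holomorphic on the same $O_\C$. A decreasing sequence of analytic subsets of a complex manifold is stationary on each compact set \cite[\S5.7]{chirka}. We apply this to the sets $\{g_4=g_5=\dots=g_j=0\}$, and find that $Z_j=Z_\infty$ on a fixed neighborhood of $q_0$ for all large $j$. Finitely many such neighborhoods cover the compact set $Z_4$. This proves (c), and with it (b) for $T=\infty$.

\section{Proof of Theorem \ref{thm:two}}\label{sec:two}

Fix $q\in X$, and take $\gamma$ from Proposition \ref{prop:forward} with $s=2$ and some $M>\|q\|_{H^2}$. For $f\in X$, let $w_f(x,k,\omega)$ be the derivative of $m_q$ in the direction $f$. Then
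\begin{equation}\label{eq:w}
w_f=-G_{k,\omega}(fm+qw_f).
\end{equation}
The function $w_f$ is continuous in $x$, real when $k$ is imaginary, and real analytic in $\omega$. By Proposition \ref{prop:forward}(b), uniqueness for the Laplace transform, and analyticity in $k$,
\begin{equation}\label{eq:Nchar}
f\in\N_\omega(q)\quad\Longleftrightarrow\quad w_f(x,i\tau,\omega)=0\ \text{ for all }x\in\pa B,\ \tau\ge\gamma.
\end{equation}
In that case $w_f$ vanishes on $\pa B$ whenever $\Im k\ge\gamma$.

\medskip\noindent\underline{Proof of Proposition \ref{prop:half}}

The constants in this proof depend only on $q$. Let $f\in\N_\omega(q)$, $\Im k\ge\gamma$, and $w_k=w_f(\cdot,k,\omega)$. By \eqref{eq:w}, the function $e^{ik\omega\cdot x}w_k$ lies in $H^2(\R^3)$ and is annihilated by $\Delta+k^2$ outside $\Bbar$. It vanishes on $\pa B$ and $k^2\notin[0,\infty)$, so it vanishes outside $B$. Thus $w_k\in X_\C$, and
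\begin{equation}\label{eq:Pw}
P_{k,\omega}w_k=-f-r_k,\qquad r_k:=f(m-1)+qw_k.
\end{equation}
Lemma \ref{lemma:hormander} and \eqref{eq:mest} give
\[
|k|\,\|e^{x\cdot\eta}w_k\|\lesssim\|e^{x\cdot\eta}f\|+\|e^{x\cdot\eta}w_k\|.
\]
Choose $L_0>2\gamma$ so large that the last term can be absorbed when $\Im k\ge L_0/2$. For these $k$, using \eqref{eq:mest} again,
\begin{equation}\label{eq:rest}
\|e^{x\cdot\eta}r_k\|\lesssim|k|^{-1}\|e^{x\cdot\eta}f\|.
\end{equation}

Let $\zeta=\xi+i\eta$, and suppose $\kappa=\kappa(\zeta,\omega)$ satisfies $\Im\kappa\ge L\ge L_0$. All the functions in \eqref{eq:Pw} have compact support, so
\[
(\zeta^2+2k\,\omega\cdot\zeta)\,\hat w_k(\zeta)=-\hat f(\zeta)-\hat r_k(\zeta).
\]
Taking $k=\kappa$ gives $\hat f(\zeta)=-\hat r_\kappa(\zeta)$. The function $k\to\hat r_k(\zeta)$ is holomorphic on the disk with center $\kappa$ and radius $\frac12\Im\kappa$. On this disk $\frac12\Im\kappa\le\Im k\le\frac32\Im\kappa$, so the mean value inequality gives
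\[
|\hat f(\zeta)|^2\le\frac9\pi\int_{\Im k\ge L/2}\frac{|\hat r_k(\zeta)|^2}{(\Im k)^2}\,dA(k),
\]
where $dA$ is area measure. The right side no longer involves $\kappa$. We integrate in $\xi$, and use Plancherel's theorem and \eqref{eq:rest}:
\[
\int_{\Im\kappa\ge L}|\hat f(\xi+i\eta)|^2\,d\xi\lesssim\|e^{x\cdot\eta}f\|^2\int_{\Im k\ge L/2}\frac{dA(k)}{|k|^2(\Im k)^2}=\frac{2\pi}{L^2}\,\|e^{x\cdot\eta}f\|^2.
\]

\medskip\noindent\underline{Proof of Proposition \ref{prop:visible}}

We may assume $V\ne\{0\}$. Let $f_1,\dots,f_d$ be a basis of $V$. Consider the real matrix with $d$ columns and infinitely many rows
\[
\big(w_{f_1}(x,i\tau,\omega),\ \dots,\ w_{f_d}(x,i\tau,\omega)\big),\qquad x\in\pa B,\ \tau\ge\gamma.
\]
Its entries are real analytic in $\omega$. By \eqref{eq:Nchar}, $E$ is the common zero set of its $d\times d$ minors. So $E$ is closed, and it is enough to show that one of these minors is not identically zero.

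Suppose instead that the largest rank $\varrho$ of the matrix, over all $\omega$, is less than $d$. After reordering the basis, there are $\varrho$ rows, with entries $a_{ij}(\omega)$, for which $\det(a_{ij})_{i,j\le\varrho}$ is not identically zero. Define
\[
f_\omega:=\det\begin{pmatrix}a_{11}(\omega)&\cdots&a_{1,\varrho+1}(\omega)\\ \vdots&&\vdots\\ a_{\varrho1}(\omega)&\cdots&a_{\varrho,\varrho+1}(\omega)\\ f_1&\cdots&f_{\varrho+1}\end{pmatrix}=\sum_{j=1}^{\varrho+1}c_j(\omega)f_j,
\]
with $f_\omega=f_1$ if $\varrho=0$. The $c_j$ are real analytic on $S^2$, and $c_{\varrho+1}$ is not identically zero. Each number $w_{f_\omega}(x,i\tau,\omega)$ is a determinant formed from $\varrho+1$ rows and columns of our matrix, so it vanishes. Hence
\begin{equation}\label{eq:family}
f_\omega\in\N_\omega(q)\qquad\text{for {\bf every} }\omega\in S^2.
\end{equation}

Let $\G$ be the complex span of the $c_j$. A nonzero element of $\G$ cannot vanish on an open set. By the compactness of $S^2$ and of the unit sphere of $\G$, there is a $C_\G$ with
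\begin{equation}\label{eq:caps}
\int_{S^2}|g|^2\,d\omega\le C_\G\int_{\omega\cdot e\ge1/2}|g|^2\,d\omega,\qquad g\in\G,\ e\in S^2.
\end{equation}
For each $\zeta\in\C^3$, the function $\omega\to\hat f_\omega(\zeta)=\sum_jc_j(\omega)\hat f_j(\zeta)$ belongs to $\G$.

Let $L\ge L_0$, $\eta=(0,0,\sigma)$ with $\sigma\ge10L$, and $\zeta=\xi+i\eta$. Put
\[
J(\sigma):=\int_{S^2}\|e^{x\cdot\eta}f_\omega\|^2\,d\omega>0.
\]
If $|\xi_3|\ge10L$, Lemma \ref{lemma:cap} provides a cap $\{\omega\cdot e\ge1/2\}$ on which $\Im\kappa(\zeta,\omega)\ge L$. So, by \eqref{eq:caps},
\[
\int_{S^2}|\hat f_\omega(\zeta)|^2\,d\omega\le C_\G\int_{\{\omega\,:\ \Im\kappa(\zeta,\omega)\ge L\}}|\hat f_\omega(\zeta)|^2\,d\omega.
\]
We integrate over these $\xi$ and exchange the order of integration. By \eqref{eq:family}, Proposition \ref{prop:half} applies for each $\omega$, and
\[
\int_{|\xi_3|\ge10L}\int_{S^2}|\hat f_\omega(\zeta)|^2\,d\omega\,d\xi\le\frac{C\,C_\G}{L^2}\,J(\sigma).
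\]
For fixed $L$, the integral over the remaining slab $|\xi_3|\le10L$ is $o(J(\sigma))$ as $\sigma\to\infty$, by Lemma \ref{lemma:slab}. Adding the two parts and using Plancherel's theorem,
\[
(2\pi)^3J(\sigma)\le\big(C\,C_\G\,L^{-2}+o(1)\big)J(\sigma).
\]
Choosing first $L$ and then $\sigma$ large, we reach a contradiction.

\medskip\noindent\underline{Conclusion}

The space $V=\ker\B'_{\omega_1}(q)$ is finite dimensional by Proposition \ref{prop:born}(c). Let $E$ be the set given by Proposition \ref{prop:visible} for this $V$, and let $\omega_2\notin E$. The subspaces $V\cap\ker\F'_{\omega_2,T}(q)$ decrease with $T$ and have trivial intersection, so one of them is trivial. For that $T$, the map
\[
\Phi:=(\B_{\omega_1},\F_{\omega_2,T}):X\to H^2\times L^2
\]
has an injective derivative at $q$. The last term in \eqref{eq:fredholm} is compact, so injectivity implies $\|f\|_{H^2}\lesssim\|\Phi'(q)f\|_{H^2\times L^2}$. Since $\Phi$ is $C^1$,
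\[
\|\Phi(q_1)-\Phi(q_2)-\Phi'(q)(q_1-q_2)\|_{H^2\times L^2}=o(1)\,\|q_1-q_2\|_{H^2}
\]
as $q_1,q_2\to q$. This gives the stability estimate. The injectivity statement then follows from Proposition \ref{prop:born}(a).

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

Choose $\ell\ge3$ as in Theorem \ref{thm:one}(a) for $s=3$. The data for $\omega_1$ show that $q'$ is smooth and that $\|q'\|_{H^3}$ is bounded in terms of $M$. Let $f=q'-q$. By \eqref{eq:fixed} and the Lipschitz continuity of $\K_{\omega_1}$, we have $\|f\|_{H^{9/4}}\lesssim\|f\|_{H^2}$. Interpolation gives $\|f\|_{H^2}\le\|f\|_{H^{9/4}}^{8/9}\|f\|^{1/9}$, and hence
\begin{equation}\label{eq:band}
\|f\|_{H^2}\le C_M\|f\|.
\end{equation}

We now use the familiar fact that a function with many vanishing projections is highly oscillatory; compare \cite{ssw}. Apply \eqref{eq:shell} to $b_1$ for each direction $\omega_j$. It shows that $f$ has zero integral over every line parallel to $\omega_j$, so $\hat f$ vanishes on the $N$ distinct planes $\omega_j^\perp$. If $f\ne0$, the first nonzero homogeneous term in the Taylor series of $\hat f$ at the origin vanishes on these planes. It is then divisible by $N$ pairwise non-proportional linear forms, so its degree is at least $N$. Hence $f$ is orthogonal in $L^2(B)$ to the polynomials of degree less than $N$.

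Let $\Pi_N$ be the orthogonal projection onto these polynomials. Since $\Pi_N\to I$ strongly and $X\subset L^2(B)$ is compact, the norm $\ep_N$ of $I-\Pi_N:X\to L^2(B)$ tends to zero. By \eqref{eq:band},
\[
\|f\|=\|(I-\Pi_N)f\|_{L^2(B)}\le\ep_NC_M\|f\|.
\]
So $f=0$ once $\ep_NC_M<1$.

Finally, suppose $N=1$ and $M\le1$. By \eqref{eq:L2} and the $H^3$ bound,
\[
\|q'\|_{H^2}\le\|q'\|_{H^3}^{2/3}\|q'\|^{1/3}\lesssim M^{1/3}.
\]
If $M$ is small, then $q$ and $q'$ lie in a small ball of $X$. Since $\K_{\omega_1}'(0)=0$, the map $\K_{\omega_1}$ into $H^2$ has Lipschitz constant at most $1/2$ on that ball. Then \eqref{eq:fixed} gives $q'=q$.

\appendix
\section{Appendix}

\subsection{Proof of Proposition \ref{prop:forward}}\label{subsec:forward}

We first show that, for $\rho\in C_c^\infty(\R^3)$ and $s\ge0$,
\begin{equation}\label{eq:Gest}
\|\rho\,G_{k,\omega}\,\rho\|_{H^s\to H^s}\lesssim|k|^{-1},\qquad\Im k\ge0,\ k\neq0.
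\end{equation}
We have $G_{k,\omega}=e^{-ik\omega\cdot x}R_0(k)e^{ik\omega\cdot x}$, where $R_0(k)$ is the outgoing resolvent of $-\Delta$. For real $k$ and $s=0$, \eqref{eq:Gest} is therefore the standard estimate $\|\rho R_0(k)\rho\|_{L^2\to L^2}\lesssim\la k\ra^{-1}$ of \cite[Theorem 3.1]{dz}. For $\Im k\ge0$ the kernel of $G_{k,\omega}$ is bounded by $(4\pi|x-x'|)^{-1}$. So the holomorphic function $k\,\rho G_{k,\omega}\rho$ is $O(|k|)$ in the upper half plane and bounded on the real axis. By the Phragm\'en--Lindel\"of principle it is bounded. Since $G_{k,\omega}$ commutes with derivatives, \eqref{eq:Gest} follows for integer $s$, and then for all $s$ by interpolation.

By \eqref{eq:Gest}, the operator $qG_{k,\omega}$ on $X^s_\C$ has norm $\lesssim M/|k|$. Choose $\gamma$ so that this norm is at most $1/2$ for $\Im k\ge\gamma$. The equation for $m$ is equivalent to $(I+qG_{k,\omega})(qm)=q$ together with $m=1-G_{k,\omega}(qm)$. Hence
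\begin{equation}\label{eq:neumann}
m=1-G_{k,\omega}\sum_{j\ge0}(-qG_{k,\omega})^jq.
\end{equation}
This gives \eqref{eq:mest}, on any fixed ball. The operator $I+qG_{k,\omega}$ is holomorphic in $(q,k,\omega)\in X^s_\C\times\C\times\C^3$, so its inverse is holomorphic wherever it exists. This proves (a).

By \eqref{eq:mest} and the Paley--Wiener theorem, $m-1$ is the transform of a function $u$ supported in $t\ge0$, with $e^{-\gamma t}u\in L^2(\R;H^s_{loc})$. Define $U$ by the formula in (b). Its transform $\psi=e^{ik\omega\cdot x}m$ satisfies $\psi=e^{ik\omega\cdot x}-R_0(k)(q\psi)$. So $U-\delta(t-x\cdot\omega)$ is the retarded potential of $-qU$, and $qU$ vanishes for $t<-1$. Thus $U$ solves \eqref{eq:Ude}, \eqref{eq:Uic}. The series \eqref{eq:neumann} for $m-1$ converges in $L^2(\{\Im k=\gamma\};H^s(2B))$, uniformly for $\|q\|_{H^s}\le M$. Plancherel's theorem and the trace theorem then show that $\F_{\omega,T}$ is entire.

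Uniqueness of $U$, and uniqueness for the exterior Dirichlet problem for $\Box$, follow by mollifying in $t$ and applying the energy estimate. The latter gives (c).

\subsection{H\"ormander's inequality}

The following lemma is a case of an inequality in \cite{hormander}. We include the proof because we need the constant to be uniform.

\begin{lemma}\label{lemma:hormander}
There is an absolute constant $C$ so that, for all $k\in\C$, $\omega\in S^2$, $\eta\in\R^3$ and $w\in X_\C$,
\[
|k|\,\|e^{x\cdot\eta}w\|\le C\,\|e^{x\cdot\eta}P_{k,\omega}w\|.
\]
\end{lemma}

\begin{proof}
By approximation we may take $v=e^{x\cdot\eta}w\in C_c^\infty(2B)$. For a complex polynomial $p$, write $pv$ for $p(-i\nabla)v$, and put $p_j=\pa_jp$. Then $p(x_jv)=x_j\,pv-i\,p_jv$. We take the inner product with $p_jv$. By Plancherel's theorem,
\[
\big|\big(p(x_jv),p_jv\big)\big|\le\|p_j(x_jv)\|\,\|pv\|\le\big(2\|p_jv\|+\|p_{jj}v\|\big)\|pv\|.
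\]
Therefore $\|p_jv\|^2\le(4\|p_jv\|+\|p_{jj}v\|)\|pv\|$. If $\deg p\le1$, this gives $\|p_jv\|\le4\|pv\|$. If $\deg p=2$, it follows that $\|p_{jj}v\|\le4\|p_jv\|$ and $\|p_jv\|\le8\|pv\|$.

Now take $p(\xi)=(\xi+i\eta+k\omega)^2-k^2$, so that $pv=e^{x\cdot\eta}P_{k,\omega}w$. Since $p_{11}=2$, we have $\|v\|\le16\|pv\|$. Also $|k|^2\le|p(\xi)|+\frac14\sum_j|p_j(\xi)|^2$ for real $\xi$. Hence
\[
|k|^2\|v\|^2\le\|pv\|\,\|v\|+\tfrac14\sum_j\|p_jv\|^2\lesssim\|pv\|^2.\qedhere
\]
\end{proof}

\subsection{Three elementary lemmas}

\begin{lemma}\label{lemma:trace}
Fix $\gamma>0$ and $s\ge2$. For $h\in X^s_\C$, $l\in\R$ and $\lambda=l+i\gamma$,
\[
\int_{S^2}\la l(\theta-\omega)\ra^{2s}\,\big|\hat h(\lambda(\theta-\omega))\big|^2\,\la l\ra^2\,d\theta\lesssim\|h\|_{H^s}^2.
\]
\end{lemma}

\begin{proof}
Since $h=\chi_1h$, we have $\hat h(\xi+i\eta)=(2\pi)^{-3}\int\hat\chi_1(\xi-\xi'+i\eta)\hat h(\xi')\,d\xi'$. For $|\eta|\le2\gamma$ the kernel decays rapidly in $\xi-\xi'$, uniformly in $\eta$. So, by the Cauchy--Schwarz inequality,
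\[
\la\xi\ra^{2s}|\hat h(\xi+i\eta)|^2\lesssim\int\la\xi-\xi'\ra^{-4}\la\xi'\ra^{2s}|\hat h(\xi')|^2\,d\xi'.
\]
Take $\xi+i\eta=\lambda(\theta-\omega)$, and note that $\int_{S^2}\la l(\theta-\omega)-\xi'\ra^{-4}\la l\ra^2\,d\theta$ is bounded uniformly in $l$ and $\xi'$.
\end{proof}

\begin{lemma}\label{lemma:cap}
Let $L>0$ and $\zeta=\xi+i\eta$, with $|\eta|\ge10L$ and $|\xi\cdot\eta|\ge10L|\eta|$. There is an $e\in S^2$ so that $\Im\kappa(\zeta,\omega)\ge L$ for all $\omega\in S^2$ with $\omega\cdot e\ge1/2$.
\end{lemma}

\begin{proof}
Write $\zeta^2=a+ib$, where $a=|\xi|^2-|\eta|^2$ and $b=2\,\xi\cdot\eta\ne0$, and put $v=a\eta-b\xi$. Direct calculation gives
\[
\Im\kappa(\zeta,\omega)=\frac{\omega\cdot v}{2|\omega\cdot\zeta|^2},\qquad|v|^2=a^2|\eta|^2-ab^2+b^2|\xi|^2=|\zeta^2|^2|\eta|^2.
\]
Let $e=v/|v|$. If $\omega\cdot e\ge1/2$, then $\omega\cdot\zeta\ne0$ and
\[
\Im\kappa(\zeta,\omega)\ge\frac{|\eta|\,|\zeta^2|}{4(|\xi|^2+|\eta|^2)}.
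\]
If $|\xi|\le2|\eta|$, we use $|\zeta^2|\ge|b|\ge20L|\eta|$, and the right side is at least $L$. If $|\xi|\ge2|\eta|$, we use $|\zeta^2|\ge a\ge\frac35(|\xi|^2+|\eta|^2)$, and the right side is at least $\frac3{20}|\eta|\ge L$.
\end{proof}

\begin{lemma}\label{lemma:slab}
Let $F(x,\omega)$ be a nonzero element of $L^2(\R^3\times S^2)$ which vanishes for $x\notin B$. Let $\eta=(0,0,\sigma)$ and $J(\sigma)=\|e^{\sigma x_3}F\|^2_{L^2(\R^3\times S^2)}$. For each $R>0$,
\[
\int_{S^2}\int_{|\xi_3|\le R}|\hat F(\xi+i\eta,\omega)|^2\,d\xi\,d\omega=o(J(\sigma)),\qquad\sigma\to\infty.
\]
\end{lemma}

\begin{proof}
Let $h$ be the maximum of $x_3$ on the support of $F$, and let $\ep>0$. Split $e^{\sigma x_3}F=F_1+F_2$, where $F_1$ is the part in $x_3>h-\ep$. Since $F$ does not vanish almost everywhere in $x_3>h-\ep/2$, we have $J(\sigma)\gtrsim e^{2\sigma(h-\ep/2)}$. On the other hand $\|F_2\|_{L^2}^2\lesssim e^{2\sigma(h-\ep)}$, so $F_2$ contributes $o(J(\sigma))$. For $F_1$ we use Plancherel's theorem in $(x_1,x_2)$ and the Cauchy--Schwarz inequality in $x_3$. For every $\xi_3$ this gives
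\[
\int_{S^2}\int_{\R^2}|\hat F_1(\xi,\omega)|^2\,d\xi_1\,d\xi_2\,d\omega\le(2\pi)^2\ep\,J(\sigma).
\]
So $F_1$ contributes at most a constant times $R\ep J(\sigma)$, and $\ep$ is arbitrary.
\end{proof}

\end{document}
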